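\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Flux}{\mathcal{F}}
\newcommand{\Waves}{\mathcal{W}}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\supp}{supp}

\begin{document}

\title[Breakdown for all compactly supported data]{Breakdown for all compactly supported data in $2D$ and $3D$ multi-speed hyperbolic systems: Every wave feeds the fastest one, with applications to elasticity and crystal optics}
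\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that for a large class of multi-speed quasilinear hyperbolic systems in two and three spatial dimensions, \emph{every} non-trivial compactly supported solution breaks down in finite time. We assume no symmetry, no initial compression, and no smallness of derivatives, and the unknowns may be fully coupled in the principal part. The class is defined by the genuine nonlinearity of a fastest wave and a sign condition on the quadratic terms. For an elastic solid, the condition says that the wave speeds respond with a common sign to a uniaxial strain. It holds for the St.~Venant--Kirchhoff and Blatz--Ko materials and for the measured constants of steel, and it also holds in a class of nonlinear crystals. Breakdown means that before an explicit time, which depends only on the energy and the radius of the support, the solution either loses H\"older regularity of every order above $1/3$ or reaches a fixed amplitude determined by the material. For a class of globally hyperbolic elastic and dielectric materials, we remove the second alternative: all non-zero compactly supported data, of any amplitude, lead to gradient blowup.

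The mechanism is rectification. Under the sign condition, each wave, slow or fast, generates a long compressive wave in the fastest family. Conservation of energy prevents this source from dying out, and the long wave would eventually have to overtake the front of the solution. To detect the sign, we use compensated compactness, so that we need it only on the plane waves of the linearized system.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}\label{S:INTRO}

In one spatial dimension, John \cite{J74} proved that for genuinely nonlinear, strictly hyperbolic systems, all small non-zero compactly supported data lead to a singularity. The purpose of this paper is to prove a statement of this universal kind in two and three dimensions, for systems with several speeds of propagation.

Our starting point is the work \cite{Sp} of Speck, who proved stable shock formation for two coupled wave equations with distinct speeds. In that work, the fast wave is close to a simple plane wave, the slow wave is much smaller, and the principal part of the fast equation involves only the fast unknown. Speck named elasticity and crystal optics as theories whose coupling lies beyond that framework. We treat both, with a different emphasis. Instead of describing the singularities of a particular open set of solutions, we ask whether \emph{any} solution escapes breakdown. The slow waves are then no longer passive. They may carry all of the initial energy, and in that case they are the cause of the breakdown.

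\begin{theorem}[\textbf{Main theorem} (very rough statement)]\label{T:ROUGH}
Consider a system of conservation laws with a convex energy, in at most three unbounded spatial directions, that satisfies the sign condition of Subsect.~\ref{SS:SYSTEMS}. There is a $\delta>0$ such that no non-zero solution with compactly supported, mean-zero data can remain continuous, energy-conserving, and bounded by $\delta$ for all time. In elasticity and crystal optics, no assumption on the mean is needed.
\end{theorem}

The precise statement is Theorem~\ref{T:MAIN}. Weak solutions that are H\"older continuous of order greater than $1/3$ conserve energy. Thus the theorem also rules out continuing a classical solution, at amplitude $\le\delta$, as a global weak solution that is smoother than the $C^{1/3}$ cusp of Burgers' equation.

\subsection{A more precise summary of the main results}
The displacement $U$ of a homogeneous hyperelastic body filling $\R^3$ satisfies
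\begin{equation}\label{E:ELASTICITY}
\partial_t^2U=\dv DW(\Id+\nabla U).
\end{equation}
For an isotropic body with a stress-free reference state, the stored energy can be expanded in terms of the strain $\mathsf E=\frac12(F^{\top}F-\Id)$ as follows:
\begin{equation}\label{E:LANDAU}
W(F)=\frac{\lambda}{2}(\tr\mathsf E)^2+\mu\tr\mathsf E^2+\frac{\mathsf A}{3}\tr\mathsf E^3+\mathsf B\tr\mathsf E\,\tr\mathsf E^2+\frac{\mathsf C}{3}(\tr\mathsf E)^3+O(|\mathsf E|^4).
\end{equation}
We assume that $W$ is smooth near $\Id$, that $\mu>0$, and that $\lambda+\mu>0$. We set
\begin{equation}\label{E:GAMMAS}
\begin{aligned}
\gamma_1&:=\tfrac32(\lambda+2\mu)+\mathsf A+3\mathsf B+\mathsf C,&\qquad \gamma_2&:=\tfrac12\lambda+\mathsf B+\mathsf C,\\
\gamma_3&:=\tfrac12(\lambda+2\mu+\mathsf B)+\tfrac14\mathsf A,& \gamma_4&:=\tfrac12(\lambda+\mathsf B).
\end{aligned}
\end{equation}
Up to a factor of $2$, these are the rates at which a uniaxial strain changes the squared speeds of four waves. The first two are the pressure waves moving along and across the axis of strain, and the last two are the corresponding shear waves. The null condition is $\gamma_1=0$.

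\begin{theorem}[\textbf{Every elastic disturbance breaks down}]\label{T:ELASTIC}
Assume that
\begin{equation}\label{E:ELASTICSIGN}
\gamma_1\neq0,\qquad \gamma_1\gamma_j\ge0\quad(j=2,3,4),\qquad(\gamma_3,\gamma_4)\neq(0,0).
\end{equation}
There are constants $\delta,C>0$, depending only on $W$, with the following property. Consider any non-zero smooth data for \eqref{E:ELASTICITY} that are supported in $\{|x|\le R\}$ and satisfy $\sup|\partial_{t,x}U|<\delta$. Denote their energy by $\eps^2R^3$. Then no later than the time
\[
R\exp(C\eps^{-5}),
\]
either $\|\partial_{t,x}^2U\|_{L^\infty}$ blows up or $\|\partial_{t,x}U\|_{L^\infty}$ reaches $\delta$. If the initial displacement and velocity are divergence-free (pure shear), then $\eps^{-5}$ can be replaced by $\eps^{-2}$.
\end{theorem}

Nothing is assumed about the size of $R$ or of the second and higher derivatives of the data. Condition \eqref{E:ELASTICSIGN} holds for the St.~Venant--Kirchhoff material ($\mathsf A=\mathsf B=\mathsf C=0$) with $\lambda\ge0$. It holds for the Blatz--Ko material $W=\frac\mu2(|F^{-1}|^2+2\det F)$, for which $\gamma_1,\gamma_3<0$ and $\gamma_2=\gamma_4=0$. The measurements of rail steel in \cite{EB} give $(\gamma_1,\gamma_2,\gamma_3,\gamma_4)\approx-(1080,190,170,75)$ GPa. Corollary~\ref{C:WAVESYSTEMS} treats anisotropic bodies and more general wave systems, and Corollary~\ref{C:OPTICS} treats crystal optics.

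Some alternative involving the amplitude is to be expected, since \eqref{E:LANDAU} says nothing about large strains. Under a global version of the sign condition, it disappears.

\begin{theorem}[\textbf{Blowup at arbitrary amplitude} (rough statement)]\label{T:ROUGHLARGE}
For the globally hyperbolic elastic and dielectric materials of Theorem~\ref{T:LARGE}, all non-zero smooth compactly supported data on $\R^3$, of any size, lead to gradient blowup in finite time.
\end{theorem}

\begin{remark}[\textbf{What we do not prove}]
We do not describe the first singularity, and we do not claim that our lifespan bounds are sharp. In Theorem~\ref{T:ELASTIC}, we cannot exclude the second alternative. We can say that it must recur at arbitrarily late times in any global smooth solution, and that it forces large gradients when the energy is small; see Remark~\ref{R:AMPLITUDE}. Our theorems say nothing about genuinely nonlinear materials that violate \eqref{E:ELASTICSIGN}. We also rely on the conservation form of the equations, so our results do not contain those of \cite{Sp}.
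\end{remark}

\subsection{Paper outline}
In the rest of Sect.~\ref{S:INTRO}, we discuss prior work, state our assumptions, and outline the proof. In Sect.~\ref{S:SUPPORT}, we locate the support of the solution. In Sect.~\ref{S:RICCATI}, we construct a monotone quantity that cannot be positive for a global solution. In Sect.~\ref{S:GENERATION}, which is the heart of the paper, we show that it always becomes positive. Sect.~\ref{S:LARGE} contains the argument for arbitrary amplitudes. In Sect.~\ref{S:MAIN}, we state and prove the main theorems.

\subsection{Further context and prior results}
The constructive theory of multi-dimensional shock formation was developed by Alinhac \cite{Al} and Christodoulou \cite{Ch}, and it was extended to systems with more than one speed by Luk--Speck \cite{LS} and Speck \cite{Sp}. These works require some compression or non-degeneracy in the data. Recently, Klainerman--Wang--Yang--Yu \cite{KWYY} removed such requirements for irrotational compressible flow in $3D$. They proved that each non-trivial compactly supported profile, when multiplied by a small enough constant depending on the profile, leads to a shock. They also proposed that a similar statement should hold for other equations of continuum mechanics. Our results establish breakdown for a large class of multi-speed equations, with an amplitude threshold that does not depend on the profile.

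For elasticity, John \cite{J84} proved blowup for small radial data, for which there are no shear waves. Plane symmetric shock formation was studied in \cite{ACY}, and Tahvildar-Zadeh \cite{TZ} proved breakdown for certain large data. Small solutions exist almost globally \cite{J88,KS}, and they exist globally under the null condition \cite{Ag,Si00}. We know of no earlier result that yields breakdown for all compactly supported data in elasticity or in crystal optics.

The closest work in method is that of John \cite{J81} and Sideris \cite{Si85}; see also \cite{Si26} for weak solutions. These authors average the solution and derive a Riccati inequality from the convexity of the nonlinearity. John's theorem for $\Box u=\partial_t(u_t^2)$, and Sideris' theorem for compressible fluids, require a pointwise sign for the nonlinearity and a sign for some integral of the data. Our Proposition~\ref{P:RICCATI} and Sect.~\ref{S:LARGE} follow their scheme, and exponential test functions like ours were used by Yordanov--Zhang \cite{YZ}. The positivity estimate of Proposition~\ref{P:GARDING} is a quantitative form of the quadratic theorem of compensated compactness of Murat and Tartar \cite{Ta}. Rectification, that is, the generation of a mean field by oscillatory waves, is well known in optics \cite{BFWW}, in the acoustics of solids \cite{Ca}, and in nonlinear geometric optics \cite{JMR}. What is new here is a proof that rectification, together with conservation of energy, produces the sign that the John--Sideris argument would otherwise have to assume.

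\subsection{Basic notational conventions}
We sum over repeated spatial indices. Spatial integrals are taken over all of space unless we indicate otherwise. The constants $C$, and those implicit in $O(\cdot)$, may change from line to line. Except in Sect.~\ref{S:LARGE}, they depend only on the system. They never depend on the parameters $\delta$, $\beta$, $R$, $S$ that we introduce below.

\subsection{The systems under study}\label{SS:SYSTEMS}

\subsubsection{Statement of the equations}
Our space manifold is
\[
\Sigma:=\R^n\times\T^m,\qquad n\in\{1,2,3\},\quad m\ge0,\quad d:=n+m,
\]
where $\T=\R/\mathbb Z$. The case $n=m=1$ is the setting of \cite{Sp}. We write $x'$ for the $\R^n$ component of $x$, and by a \emph{direction} we mean a unit vector in $\R^n\times\{0\}$. We study $\R^N$-valued solutions of
\begin{equation}\label{E:SYSTEM}
\partial_tV+\partial_j\Flux^j(V)=0,\qquad M^j\partial_jV=0.
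\end{equation}
The fluxes $\Flux^j$ are smooth near $0$, with $\Flux^j(0)=0$. The $M^j$ are constant real matrices, possibly zero, that encode constraints such as $\dv B=0$. We assume that there are a smooth energy density $\eta$ and smooth energy fluxes $\psi^j$ with
\[
D\psi^j=D\eta\,D\Flux^j,\qquad \eta(0)=\psi^j(0)=0,\qquad D\eta(0)=0,\qquad D^2\eta(0)>0.
\]
We equip $\R^N$ with the inner product $\langle\cdot,\cdot\rangle:=D^2\eta(0)$. The matrices $A^j:=D\Flux^j(0)$ are then symmetric, and
\begin{equation}\label{E:TAYLOR}
\eta(V)=\tfrac12|V|^2+O(|V|^3),\qquad\psi^j(V)=\tfrac12\langle V,A^jV\rangle+O(|V|^3).
\end{equation}
We write $A(\xi):=\xi_jA^j$, $M(\xi):=\xi_jM^j$, and $\Flux_\xi:=\xi_j\Flux^j$. We let $c(\xi)$ denote the largest eigenvalue of $A(\xi)$. The function $c$ is Lipschitz and positively homogeneous of degree one.

\begin{definition}[\textbf{Regular solutions}]
A \emph{regular solution} on $[0,T]$ is a continuous function on $[0,T]\times\Sigma$ that satisfies \eqref{E:SYSTEM} and the energy law
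\begin{equation}\label{E:ENERGYLAW}
\partial_t\eta(V)+\partial_j\psi^j(V)=0
\end{equation}
in the sense of distributions.
\end{definition}

Classical solutions are regular. So are weak solutions that are locally $C^\alpha$ with $\alpha>1/3$, by the commutator argument of \cite{CET}. Indeed, let the subscript $\rho$ denote spacetime mollification at scale $\rho$. Then $\Flux^j(V_\rho)-\Flux^j(V)_\rho=O(\rho^{2\alpha})$ and $\nabla V_\rho=O(\rho^{\alpha-1})$, so $V_\rho$ satisfies \eqref{E:ENERGYLAW} up to a distribution of size $O(\rho^{3\alpha-1})$.

\subsubsection{Assumptions tied to the wave speeds}

\begin{definition}[\textbf{Plane waves and leading waves}]
We define $\Waves$ to be the closed cone of all $Z\in\R^N$ such that
\[
(\tau+A(\xi))Z=0,\qquad M(\xi)Z=0
\]
for some $\tau\in\R$ and $\xi\in\R^d\setminus\{0\}$. Its elements are the amplitudes of the plane waves of the linearized system.

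A \emph{leading wave} is a pair $(\omega,r)$, where $\omega$ is a direction near which $c$ is $C^2$ and $A(\omega)r=c(\omega)r$, such that the quadratic form
\begin{equation}\label{E:QDEF}
Q(Z):=\tfrac12\big\langle r,D^2\Flux_\omega(0)[Z,Z]\big\rangle
\end{equation}
is positive definite on $\ker(A(\omega)-c(\omega))$.
\end{definition}

If $c(\omega)$ is a simple eigenvalue, then $c$ is smooth near $\omega$, and the condition on $Q$ is Lax's genuine nonlinearity together with a choice of the sign of $r$. In general, $Q(Z)$ measures how strongly a wave of amplitude $Z$ forces the leading wave.

\begin{quote}
\textbf{The sign condition.} There are leading waves $(\omega_i,r_i)$, $1\le i\le\ell$, whose forms $Q_i$ satisfy
\begin{equation}\label{E:SIGN}
Q_i\ge0\ \text{ on }\Waves,\qquad Q_1+\dots+Q_\ell>0\ \text{ on }\Waves\setminus\{0\}.
\end{equation}
\end{quote}

We make no assumption on the multiplicity or the genuine nonlinearity of the other speeds. The $Q_i$ may be indefinite on $\R^N$, as they are for steel.

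\begin{remark}[\textbf{On the need for the assumptions}]
None of our assumptions can simply be deleted. Small solutions of quasilinear wave equations are global when $n\ge4$, and in elasticity when the null condition holds. Without the second part of \eqref{E:SIGN}, the system could contain a decoupled linear slow wave. Finally, the $2D$ compressible Euler equations satisfy \eqref{E:SIGN} and admit arbitrarily small stationary vortices with compact support. These vortices have a mass deficit, so some condition on the mean is needed.
\end{remark}

\subsection{Overview of the proof of the main result}
Fix a leading wave and a small $\beta>0$, and let $\phi=e^{\beta(x\cdot\omega-c(\omega)t)}$. The quantity $f=\int\phi\langle r,V\rangle\,dx$ is conserved by the linearized flow. It measures the component of the leading wave of wavelength $1/\beta$. For the nonlinear flow, $f'\approx\beta\int\phi\,Q(V)\,dx$.

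The first step uses only genuine nonlinearity. The form $Q$ is positive on the leading wave, while the flux of energy through the level sets of $\phi$ is positive on all of the other waves. Hence $J=f-K\int\phi\,\eta\,dx$ is increasing if $K$ is large. Moreover, a regular solution cannot outrun the linear front. This leads to a Riccati inequality, which shows that $J$ cannot be positive for a global solution when $n\le3$.

For mean-zero data of energy $E$ and small $\beta$, we have $J(0)\approx-KE$. The second step shows that $J$ nevertheless becomes positive. Over times of order $1/\beta$, almost all of the energy sits at frequencies much larger than $\beta$, where the solution is nearly a superposition of linear plane waves. By \eqref{E:SIGN}, $f$ then gains a fixed multiple of $E$, no matter which waves carry the energy. Afterwards, either the energy stays where $\phi$ is of order one, and $J$ keeps growing, or it falls behind, and the negative term in $J$ disappears. In both cases, $J$ becomes positive.

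\section{The support of a regular solution}\label{S:SUPPORT}

In this section, $V$ is a regular solution on $[0,T]$ whose data $V_0$ are supported in $\{|x'|\le R\}$. We assume that on the range of $V$,
\begin{equation}\label{E:COERCIVE}
C^{-1}|V|^2\le\eta(V)\le C|V|^2,\qquad|\psi(V)|\le C\eta(V).
\end{equation}
By \eqref{E:TAYLOR}, this is automatic if $|V|\le\delta$ with $\delta$ small.

\begin{lemma}[\textbf{Regular solutions do not outrun the linear front}]\label{L:FRONT}
For every direction $\xi$, we have
\begin{equation}\label{E:FRONT}
\supp V(t)\subset\{x\cdot\xi\le R+c(\xi)t\}.
\end{equation}
Moreover, $E:=\int\eta(V)\,dx$ is independent of $t$.
\end{lemma}

\begin{proof}
We first test \eqref{E:ENERGYLAW} against $(\rho-C_0t-|x'-x_0'|)_+$, where $|\psi|\le C_0\eta$. This shows that $V=0$ for $|x'|\ge R+C_0t$. In particular, $E$ is conserved and $V$ is uniformly continuous.

Fix $\nu>c(\xi)$. By \eqref{E:TAYLOR}, there is a $\rho>0$ such that $\xi\cdot\psi(Z)\le\nu\eta(Z)$ for $|Z|\le\rho$. Let $\chi:=(x\cdot\xi-\nu t-R)_+$, and suppose that $\int\chi\eta\,dx=0$ at a time $t_0$. By uniform continuity, $|V|\le\rho$ on the support of $\chi$ for $t_0\le t\le t_0+\tau$, where $\tau>0$ is independent of $t_0$. On this interval,
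\[
\frac{d}{dt}\int\chi\eta\,dx=\int_{\{\chi>0\}}(\xi\cdot\psi-\nu\eta)\,dx\le0.
\]
Starting from $t_0=0$, we conclude in finitely many steps that $\int\chi\eta\,dx=0$ on $[0,T]$. Letting $\nu\downarrow c(\xi)$, we obtain \eqref{E:FRONT}.
\end{proof}

\begin{lemma}[\textbf{The weighted volume of the support}]\label{L:VOLUME}
Let $\omega$ be a direction near which $c$ is $C^2$. Let $0<\beta R\le1$ and $\phi:=e^{\beta(x\cdot\omega-c(\omega)t)}$. Then $\phi\le3$ on the support of $V$, and
\begin{equation}\label{E:VOLUME}
\int_{\supp V(t)}\phi\,dx\le C\beta^{-n}(1+\beta t)^{(n-1)/2}.
\end{equation}
\end{lemma}

\begin{proof}
Let $q:=x\cdot\omega-c(\omega)t$. By \eqref{E:FRONT}, $q\le R$ on the support, which gives the first claim. Since $c$ is globally Lipschitz and $C^2$ near $\omega$, there is a vector $v\perp\omega$ such that
\[
c(\omega+\zeta)\le c(\omega)+v\cdot\zeta+C|\zeta|^2\qquad\text{for all }\zeta\in\R^n\text{ with }\zeta\perp\omega.
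\]
Let $x^\perp$ be the part of $x'$ orthogonal to $\omega$. Applying \eqref{E:FRONT} in the direction of $\omega+\zeta$, and using $|\omega+\zeta|\le1+|\zeta|^2$, we find that on the support,
\[
(x^\perp-tv)\cdot\zeta\le R-q+C(R+t)|\zeta|^2.
\]
Optimizing in $\zeta$ gives $|x^\perp-tv|^2\le C(R+t)(R-q)$. Hence the left side of \eqref{E:VOLUME} is at most
\[
C(R+t)^{(n-1)/2}\int_{-\infty}^Re^{\beta q}(R-q)^{(n-1)/2}\,dq\le C(R+t)^{(n-1)/2}\beta^{-(n+1)/2}.
\]
Since $\beta R\le1$, this yields \eqref{E:VOLUME}.
\end{proof}

\section{A monotone quantity and its Riccati inequality}\label{S:RICCATI}

In Sects.~\ref{S:RICCATI} and \ref{S:GENERATION}, $V$ is a regular solution on $[0,T]$ with $|V|\le\delta$ and $E>0$. Its data are supported in $\{|x'|\le R\}$, where $R\ge1$, and $0<\beta R\le1$. We always take $\delta$ small enough that $\frac14|V|^2\le\eta(V)\le|V|^2$ and $E\le R^n$.

For each leading wave in \eqref{E:SIGN}, we set $c_i:=c(\omega_i)$ and
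\[
\phi_i:=e^{\beta(x\cdot\omega_i-c_it)},\qquad f_i(t):=\int\phi_i\langle r_i,V\rangle\,dx,\qquad h_i(t):=\int\phi_i\,\eta(V)\,dx.
\]
These functions of $t$ are $C^1$. By Lemma~\ref{L:VOLUME},
\begin{equation}\label{E:HBOUND}
0\le h_i\le3E.
\end{equation}

\begin{lemma}[\textbf{Monotonicity}]\label{L:MONOTONE}
We have
\begin{equation}\label{E:FPRIME}
\Big|f_i'-\beta\int\phi_iQ_i(V)\,dx\Big|\le C\delta\beta E.
\end{equation}
Moreover, there are constants $K,a>0$ such that for $\delta$ small, $J_i:=f_i-Kh_i$ satisfies
\begin{equation}\label{E:JPRIME}
J_i'\ge a\beta h_i.
\end{equation}
\end{lemma}

\begin{proof}
We drop the index $i$. From \eqref{E:SYSTEM} and \eqref{E:ENERGYLAW}, we obtain
\[
f'=\beta\int\phi\,\langle r,\Flux_\omega(V)-cV\rangle\,dx,\qquad h'=\beta\int\phi\,\big(\omega\cdot\psi(V)-c\,\eta(V)\big)\,dx.
\]
Since $A(\omega)$ is symmetric and $A(\omega)r=cr$, the linear term in the first integrand vanishes. Thus that integrand is $\phi\{Q(V)+O(|V|^3)\}$, which proves \eqref{E:FPRIME}. Using also \eqref{E:TAYLOR}, we find that
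\[
J'=\beta\int\phi\,\Big\{Q(V)+\frac K2\big\langle V,(c-A(\omega))V\big\rangle+O\big((1+K)|V|^3\big)\Big\}\,dx.
\]
The matrix $c-A(\omega)$ is non-negative, and $Q$ is positive definite on its kernel. Hence, for $K$ large, the quadratic part of the expression in braces is at least $2a|V|^2$ for some $a>0$. We fix such a $K$, and we take $\delta$ small enough that the cubic term is at most $a|V|^2$.
\end{proof}

\begin{proposition}[\textbf{Positivity of $J_i$ limits the lifespan}]\label{P:RICCATI}
If $J_i(t_1)>0$ for some $t_1\le T$, then
\begin{equation}\label{E:LIFESPAN}
\int_{\beta t_1}^{\beta T}\frac{ds}{(1+s)^{(n-1)/2}}\le\frac{C}{\beta^nJ_i(t_1)}.
\end{equation}
\end{proposition}

\begin{proof}
For $t\ge t_1$, we have $0<J_i\le f_i$. By the Cauchy--Schwarz inequality and \eqref{E:VOLUME},
\[
J_i^2\le C\beta^{-n}(1+\beta t)^{(n-1)/2}\,h_i.
\]
Hence \eqref{E:JPRIME} gives $-(1/J_i)'\ge C^{-1}\beta^{n+1}(1+\beta t)^{-(n-1)/2}$. We integrate this inequality over $[t_1,T]$.
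\end{proof}

\section{The generation of a compressive leading wave}\label{S:GENERATION}

\subsection{Positivity on plane waves implies positivity on average}
We extend a real quadratic form $Q$ to $\mathbb C^N$ by $Q(Z):=Q(\operatorname{Re}Z)+Q(\operatorname{Im}Z)$. We write
\[
L(\tau,\xi)Z:=\big((\tau+A(\xi))Z,\ M(\xi)Z\big).
\]

\begin{lemma}[\textbf{An algebraic inequality}]\label{L:ALGEBRA}
Let $Q$ be a quadratic form with $Q\ge0$ on $\Waves$. For each $\vartheta>0$, there is a $C_\vartheta$ such that for all $Z\in\mathbb C^N$ and $(\tau,\xi)\neq0$,
\begin{equation}\label{E:ALGEBRA}
Q(Z)\ge-\vartheta|Z|^2-C_\vartheta\frac{|L(\tau,\xi)Z|^2}{\tau^2+|\xi|^2}.
\end{equation}
\end{lemma}

\begin{proof}
Since $L$ is real, it suffices to consider real $Z$. By homogeneity, we may assume that $|Z|=1$ and $\tau^2+|\xi|^2=1$. If $L(\tau,\xi)Z=0$, then $\xi\neq0$, so $Z\in\Waves$ and $Q(Z)\ge0$. Thus $|L(\tau,\xi)Z|$ has a positive minimum on the compact set where $Q(Z)\le-\vartheta$.
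\end{proof}

The next proposition is uniform in the solution. In particular, it uses no information about the derivatives of $V$.

\begin{proposition}[\textbf{Positivity on average}]\label{P:GARDING}
Let $Q$ be a quadratic form with $Q\ge0$ on $\Waves$. Let $\phi$ be one of the $\phi_i$ or the constant $1$. For all $S\ge1$ and $\theta>0$, there are $\delta_1,\beta_1>0$, depending only on $S$, $\theta$, $Q$, and the system, with the following property. If $\delta\le\delta_1$, $\beta R\le\beta_1$, and $0\le t_a\le t_b\le\min\{T,S/\beta\}$, then
\begin{equation}\label{E:GARDING}
\beta\int_{t_a}^{t_b}\!\!\int\phi\,Q(V)\,dx\,dt\ge-\theta E.
\end{equation}
\end{proposition}

\begin{proof}
In this proof, $C$ may also depend on $Q$. We write $\phi=e^{\beta(x\cdot\omega-ct)}$, where $\omega=0$ and $c=0$ in the case $\phi=1$. We set
\[
Y:=\phi^{1/2}V,\qquad\mathcal N^j:=\phi^{1/2}\big(\Flux^j(V)-A^jV\big).
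\]
Since $\phi\le3$ on the support of $V$, we have
\begin{equation}\label{E:YBOUNDS}
\|Y(t)\|_{L^2}^2\le CE,\qquad\|\mathcal N(t)\|_{L^2}^2\le C\delta^2E,\qquad\|\mathcal N(t)\|_{L^1}\le CE.
\end{equation}
By \eqref{E:SYSTEM}, the spatial Fourier transforms, with $\xi\in\R^n\times2\pi\mathbb Z^m$, satisfy
\begin{align}
\partial_t\widehat Y+iA(\xi)\widehat Y+\frac\beta2\big(c-A(\omega)\big)\widehat Y&=-\Big(i\xi_j-\frac\beta2\omega_j\Big)\widehat{\mathcal N^j},\label{E:YEQ}\\
iM(\xi)\widehat Y&=\frac\beta2M(\omega)\widehat Y.\label{E:YCONSTRAINT}
\end{align}
Let $\Lambda\ge1$ be a large parameter, and assume that $\Lambda\beta_1\le1$. We split the frequencies at $|\xi|=\Lambda\beta$. Since $R\ge1$, we have $\Lambda\beta\le1$, so the low frequencies have no torus component.

\medskip
\noindent\textbf{Low frequencies.} Since $iA(\xi)$ is skew-Hermitian and $c-A(\omega)\ge0$, it follows from \eqref{E:YEQ} and \eqref{E:YBOUNDS} that
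\[
|\widehat Y(t,\xi)|\le C\|V_0\|_{L^1}+C(|\xi|+\beta)\,tE.
\]
We have $\|V_0\|_{L^1}\le C(R^nE)^{1/2}$ and $E\le(R^nE)^{1/2}$. Thus $|\widehat Y|^2\le C\Lambda^2S^2R^nE$ for $|\xi|\le\Lambda\beta$ and $t\le S/\beta$. Consequently,
\begin{equation}\label{E:LOW}
\beta\int_{t_a}^{t_b}\!\!\int_{|\xi|\le\Lambda\beta}|\widehat Y|^2\,d\xi\,dt\le C\Lambda^{n+2}S^3\beta_1^n\,E.
\end{equation}

\medskip
\noindent\textbf{High frequencies.} Let $\widetilde Y$ and $\widetilde{\mathcal N}$ be the spacetime Fourier transforms of $\mathbf 1_{[t_a,t_b]}Y$ and $\mathbf 1_{[t_a,t_b]}\mathcal N$. By \eqref{E:YBOUNDS},
\begin{equation}\label{E:SPACETIMEL2}
\beta\|\widetilde Y\|_{L^2}^2\le CSE,\qquad\beta\|\widetilde{\mathcal N}\|_{L^2}^2\le C\delta_1^2SE.
\end{equation}
Taking into account the jumps at $t_a$ and $t_b$, we deduce from \eqref{E:YEQ} and \eqref{E:YCONSTRAINT} that for $|\xi|>\Lambda\beta$,
\[
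|L(\tau,\xi)\widetilde Y|\le C\Big\{|\xi|\,|\widetilde{\mathcal N}|+\beta|\widetilde Y|+|\widehat Y(t_a,\xi)|+|\widehat Y(t_b,\xi)|\Big\}.
\]
For such $\xi$, we have $\int_\R(\tau^2+|\xi|^2)^{-1}d\tau\le\pi/(\Lambda\beta)$. Hence \eqref{E:YBOUNDS} and \eqref{E:SPACETIMEL2} yield
\begin{equation}\label{E:HIGH}
\beta\iint_{|\xi|>\Lambda\beta}\frac{|L(\tau,\xi)\widetilde Y|^2}{\tau^2+|\xi|^2}\,d\tau\,d\xi\le CS\big(\delta_1^2+\Lambda^{-1}\big)E.
\end{equation}

\medskip
\noindent\textbf{Conclusion.} By Plancherel's theorem, the left side of \eqref{E:GARDING} is a positive constant multiple of $\beta\iint Q(\widetilde Y)\,d\tau\,d\xi$. We use $|Q(Z)|\le C|Z|^2$ and \eqref{E:LOW} at low frequencies. We use \eqref{E:ALGEBRA}, \eqref{E:SPACETIMEL2}, and \eqref{E:HIGH} at high frequencies. The resulting lower bound is
\[
-C\Big\{\vartheta S+C_\vartheta S\big(\delta_1^2+\Lambda^{-1}\big)+\Lambda^{n+2}S^3\beta_1^n\Big\}E.
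\]
To obtain \eqref{E:GARDING}, we choose $\vartheta$ small, then $\delta_1$ small and $\Lambda$ large, and finally $\beta_1$ small.
\end{proof}

\subsection{One of the monotone quantities becomes positive}

\begin{proposition}[\textbf{Generation of compression}]\label{P:GENERATION}
Assume \eqref{E:SIGN}. There are constants $\sigma,\delta_0,\beta_0\in(0,1]$ and $S\ge1$, depending only on the system, with the following property. Suppose that $\delta\le\delta_0$, $\beta R\le\beta_0$, $T\ge S/\beta$, and
\begin{equation}\label{E:FINITIAL}
\sum_{i=1}^\ell f_i(0)\ge-\ell\sigma E.
\end{equation}
Then $J_i(S/\beta)>\sigma E$ for some $i$.
\end{proposition}

\begin{proof}
We choose the constants in the order $s_0$, $\sigma$, $S$, and then $\delta_0$ and $\beta_0$.

\medskip
\noindent\textbf{Step 1: an initial gain.} Since $\Waves$ is a closed cone, there is a $b\in(0,1]$ such that $\sum_iQ_i(Z)\ge b|Z|^2$ on $\Waves$. Let $s_0\in(0,1]$ and $t_0:=s_0/\beta$, and assume that $\delta_0,\beta_0\le s_0$. For $t\le t_0$, Lemma~\ref{L:FRONT} gives $|\phi_i-1|\le Cs_0$ on the support of $V$. Hence, by \eqref{E:FPRIME},
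\[
\sum_i\{f_i(t_0)-f_i(0)\}\ge\beta\int_0^{t_0}\!\!\int\sum_iQ_i(V)\,dx\,dt-Cs_0^2E.
\]
We fix $s_0$ so that $Cs_0\le b/2$, and we set $\sigma:=bs_0/(12\ell)$. We apply Proposition~\ref{P:GARDING} to the form $\sum_iQ_i-b|\cdot|^2$, with $\phi=1$ and $\theta=\sigma$. Since $\int|V|^2dx\ge E$ at all times, we find that for $\delta_0$ and $\beta_0$ small,
\[
\sum_i\{f_i(t_0)-f_i(0)\}\ge\tfrac12bs_0E-\sigma E\ge5\ell\sigma E.
\]
By \eqref{E:FINITIAL}, it follows that
\begin{equation}\label{E:GAIN}
\sum_if_i(t_0)\ge4\ell\sigma E.
\end{equation}

\medskip
\noindent\textbf{Step 2: the energy falls behind.} We set
\[
C_1:=\sigma+\ell(2\sigma+3K),\qquad S:=1+\frac{KC_1}{a\sigma}.
\]
Suppose, for the sake of contradiction, that $J_i(S/\beta)\le\sigma E$ for every $i$. By \eqref{E:JPRIME}, we then have $J_i\le\sigma E$ on $[0,S/\beta]$. By \eqref{E:HBOUND}, $f_j(0)\le(\sigma+3K)E$ for every $j$. Together with \eqref{E:FINITIAL}, this gives
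\[
J_i(0)\ge f_i(0)-3KE\ge-\ell(2\sigma+3K)E.
\]
Integrating \eqref{E:JPRIME}, we obtain
\[
a\beta\int_0^{S/\beta}h_i\,dt\le C_1E.
\]
By our choice of $S$, there is a time $t_i\in[1/\beta,S/\beta]$ with $Kh_i(t_i)\le\sigma E$. Therefore
\begin{equation}\label{E:LATE}
f_i(t_i)=J_i(t_i)+Kh_i(t_i)\le2\sigma E.
\end{equation}

\medskip
\noindent\textbf{Step 3: the gain is not lost.} We apply Proposition~\ref{P:GARDING} to $Q_i$ on $[t_0,t_i]$, with $\phi=\phi_i$ and $\theta=\sigma/2$. In view of \eqref{E:FPRIME}, we find that for $\delta_0$ and $\beta_0$ small,
\[
f_i(t_i)-f_i(t_0)\ge-\tfrac12\sigma E-C\delta_0SE\ge-\sigma E.
\]
By \eqref{E:LATE}, $f_i(t_0)\le3\sigma E$ for every $i$. This contradicts \eqref{E:GAIN}.
\end{proof}

\section{Solutions of arbitrary amplitude}\label{S:LARGE}

When the nonlinear part of one flux has a pointwise sign, no bound on the amplitude is needed. In this section, $\Sigma=\R^3$, and constants may depend on the solution.

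\begin{proposition}[\textbf{A signed flux must vanish}]\label{P:LARGE}
Let $V$ be a regular solution on $[0,\infty)$ that satisfies \eqref{E:COERCIVE} and whose data are supported in the unit ball. Assume that $c(\cdot)$ is $C^2$ near $\pm e_1$, with $c(\pm e_1)=c>0$. Let $y$ and $z$ be linear functions of $V$, and let $\Phi$ be a continuous function of $V$ that vanishes at $0$. Suppose that
\begin{equation}\label{E:PSYSTEM}
\partial_ty=\partial_1z,\qquad\partial_tz=\partial_1(c^2y+\Phi),
\end{equation}
up to $\partial_2$ and $\partial_3$ derivatives of continuous functions of $V$. Suppose also that
\begin{equation}\label{E:PHISIGN}
\Phi\ge\frac{y^2}{C(1+|V|^2)},\qquad\int y\,dx\Big|_{t=0}=\int z\,dx\Big|_{t=0}=0.
\end{equation}
Then $\Phi=0$ for $t>1/c$.
\end{proposition}

\begin{proof}
Let $q:=x_1-ct$. It suffices to show that $\Phi=0$ on $\{q<-1\}$. Indeed, the hypotheses are invariant under $(x_1,z)\mapsto(-x_1,-z)$, and the sets $\{\pm x_1<ct-1\}$ cover $\R^3$ when $ct>1$.

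Let $X=X(q)$ be smooth, let $\mathcal X$ be a primitive of $X$, and set $f(t):=\int X(cy-z)\,dx$. From \eqref{E:PSYSTEM}, we compute that
\begin{equation}\label{E:LARGEIDS}
f'=\int X'\Phi\,dx,\qquad f=\frac{d}{dt}\int\mathcal Xy\,dx+2c\int Xy\,dx.
\end{equation}

Suppose that $\Phi>0$ at a point with $q=q_0<-1$. Let $X_0$ be a smooth non-decreasing function that vanishes near $-\infty$, is constant on $[-1,\infty)$, and has $X_0'(q_0)>0$. We take $X:=X_0+\nu e^q$ with $\nu>0$, and we normalize $\mathcal X$ by $\mathcal X(-\infty)=0$. By \eqref{E:PHISIGN}, $f(0)=O(\nu)$. On the other hand, $\int_0^{T_0}\!\int X_0'\Phi\,dx\,dt$ is positive for some $T_0\ge1$, and it does not depend on $\nu$. We may therefore fix $\nu$ so small that $f(T_0)>0$.

On the support of $V$, we have $q\le1$, and hence $X+\mathcal X\le Ce^q\le CX'$. By \eqref{E:VOLUME} and conservation of energy,
\[
\int_{\supp V(t)}e^q(1+|V|^2)\,dx\le Ct\qquad\text{for }t\ge1.
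\]
The Cauchy--Schwarz inequality and \eqref{E:PHISIGN} now give
\begin{equation}\label{E:LARGECS}
f(t)\le Ct^{1/2},\qquad\int e^q|y|\,dx\le C\big(tf'(t)\big)^{1/2}.
\end{equation}

For $T\ge T_0$, choose a non-negative $\theta\in C_c^\infty((T,2T))$ with $\int\theta\,dt=1$ and $|\theta|+|\theta'|\le C/T$. We use the monotonicity of $f$, then the second identity in \eqref{E:LARGEIDS}, and then \eqref{E:LARGECS}, to obtain
\[
f(T)\le\int\theta f\,dt\le\frac CT\int_T^{2T}\!\!\int e^q|y|\,dx\,dt\le C\big(f(2T)-f(T)\big)^{1/2}.
\]
Thus $f(2T)\ge f(T)+f(T)^2/C$. It follows that the sequence $f(2^jT_0)$ tends to infinity, and that it eventually at least doubles at each step. This contradicts the first bound in \eqref{E:LARGECS}.
\end{proof}

\section{The main breakdown theorems}\label{S:MAIN}

\subsection{General systems}

\begin{theorem}[\textbf{Breakdown for all data}]\label{T:MAIN}
Consider a system \eqref{E:SYSTEM} that satisfies the assumptions of Subsect.~\ref{SS:SYSTEMS}, including \eqref{E:SIGN}. There are constants $\delta,\sigma_*,C_*>0$, depending only on the system, with the following property. Let $V$ be a regular solution on $[0,T]$ with $|V|\le\delta$. Assume that its data $V_0$ are non-zero and supported in $\{|x'|\le R\}$, where $R\ge1$. Write $E=\int\eta(V_0)\,dx=\eps^2R^n$, and assume that
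\begin{equation}\label{E:MEAN}
\int\langle r_1+\dots+r_\ell,V_0\rangle\,dx\ge-\sigma_*E.
\end{equation}
Then
\begin{equation}\label{E:MAINBOUND}
T\le\begin{cases}C_*R\,\eps^{-4}&\text{if }n=1,\\ C_*R\,\eps^{-9}&\text{if }n=2,\\ R\exp(C_*\eps^{-5})&\text{if }n=3.\end{cases}
\end{equation}
If, for every $i$, the function $\langle r_i,V_0\rangle$ has integral zero over each hyperplane $\{x\cdot\omega_i=s\}$, then the three exponents $4,9,5$ can be replaced by $2,4,2$.
\end{theorem}

\begin{proof}
Let $\sigma,\delta_0,\beta_0,S$ be as in Proposition~\ref{P:GENERATION}. We take $\delta\le\delta_0$ and $\sigma_*:=\ell\sigma/2$, and we recall that $\eps\le1$. For $\beta R\le1$, we have
\[
\Big|f_i(0)-\int\langle r_i,V_0\rangle\,dx\Big|\le C\beta R\,\|V_0\|_{L^1}\le C\beta R\,\eps^{-1}E.
\]
We choose $\beta R=\beta_2\eps$, where $\beta_2\le\beta_0$ is a constant such that the right side is at most $\sigma E/2$. Then \eqref{E:FINITIAL} holds. Under the last hypothesis of the theorem, $f_i(0)=0$ for all $\beta$, and we choose $\beta R=\beta_0$ instead.

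Let $Z:=(\beta^nE)^{-1}\ge1$. If $T\ge S/\beta$, then Propositions~\ref{P:GENERATION} and \ref{P:RICCATI} give
\[
\int_S^{\beta T}\frac{ds}{(1+s)^{(n-1)/2}}\le CZ.
\]
Whether or not $T\ge S/\beta$, we conclude that $\beta T$ is at most $CZ$, $CZ^2$, and $e^{CZ}$ for $n=1,2,3$, respectively. For the first choice of $\beta$, we have $Z\le C\eps^{-n-2}$. For the second, we have $Z\le C\eps^{-2}$. The stated bounds follow.
\end{proof}

When $m=0$, the restriction $R\ge1$ can be removed by scaling. For smooth data, we combine the theorem with the standard continuation principle \cite[Theorem~2.2]{Ma}. It states that a smooth solution of a symmetrizable hyperbolic system can be continued as long as its first derivatives are bounded and its values stay in a compact subset of the state space. Thus, within the time \eqref{E:MAINBOUND} (after enlarging $C_*$), either $\|\partial_{t,x}V\|_{L^\infty}$ blows up or $\|V\|_{L^\infty}$ reaches $\delta$.

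\begin{remark}[\textbf{On the amplitude alternative}]\label{R:AMPLITUDE}
Let $\Sigma=\R^n$. If $|V|$ first reaches $\delta$ at some point, then $|V|\ge\delta/2$ on a ball of radius $\delta/(2\|\nabla V\|_{L^\infty})$ about that point. Hence $\|\nabla V\|_{L^\infty}\ge C^{-1}\delta^{1+2/n}E^{-1/n}$ at that time.

Next, consider a non-zero global smooth solution of any amplitude, with compactly supported data for which the left side of \eqref{E:MEAN} is non-negative. That integral is conserved. Moreover, $V$ solves a linear system $\partial_tV+A^j\partial_jV=\mathcal BV$ with $\mathcal B$ locally bounded, so it remains compactly supported and non-zero. We may therefore apply the theorem starting from any time, which shows that $\limsup_{t\to\infty}\|V(t)\|_{L^\infty}\ge\delta$. In particular, no such solution decays.
\end{remark}

\subsection{Quasilinear wave systems and elasticity}
Let $\widetilde W$ be a smooth function near $0\in\R^{k\times d}$, with $\widetilde W(0)=0$, $D\widetilde W(0)=0$, and $D^2\widetilde W(0)>0$. We consider the system
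\begin{equation}\label{E:WAVESYSTEM}
\partial_t^2U=\dv D\widetilde W(\nabla U).
\end{equation}
With $V=(v,H):=(\partial_tU,\nabla U)$, it takes the form \eqref{E:SYSTEM}, where
\[
\Flux_\xi(V)=\big(-D\widetilde W(H)\xi,\ -v\otimes\xi\big),\qquad\eta=\tfrac12|v|^2+\widetilde W(H),
\]
and the constraint is $\curl H=0$. We define the symmetric acoustic matrix $\mathbb A(\xi)$ by $b\cdot\mathbb A(\xi)b=D^2\widetilde W(0)[b\otimes\xi,b\otimes\xi]$.

\begin{corollary}[\textbf{Wave systems with multiple speeds}]\label{C:WAVESYSTEMS}
Let $\omega_i$ be finitely many directions. Assume that the largest eigenvalue of $\mathbb A(\omega_i)$ is simple, with eigenvector $a_i$, and set
\[
\Gamma_i(b,\xi):=\tfrac12D^3\widetilde W(0)[a_i\otimes\omega_i,\ b\otimes\xi,\ b\otimes\xi].
\]
Assume that $\Gamma_i(a_i,\omega_i)>0$. Assume also that $\Gamma_i(b,\xi)\ge0$ and $\sum_i\Gamma_i(b,\xi)>0$ whenever $\xi\neq0$ and $b$ is an eigenvector of $\mathbb A(\xi)$. Then Theorem~\ref{T:MAIN} applies to all non-zero compactly supported data $(U,\partial_tU)|_{t=0}$ for \eqref{E:WAVESYSTEM}.
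\end{corollary}

\begin{proof}
The constraint $M(\xi)V=0$ means that $H=b\otimes\xi$ for some $b$. The equation $(\tau+A(\xi))V=0$ then means that $v=\tau b$ and $\mathbb A(\xi)b=\tau^2b$. This identifies $\Waves$. The largest eigenvalue $c_i$ of $A(\pm\omega_i)$ is the square root of the largest eigenvalue of $\mathbb A(\omega_i)$. It is simple, with eigenvector
\[
r_i^\pm:=(\mp c_ia_i,\ a_i\otimes\omega_i).
\]
For both of the pairs $(\pm\omega_i,r_i^\pm)$, the form \eqref{E:QDEF} is
\[
Q(V)=\tfrac12c_i\,D^3\widetilde W(0)[a_i\otimes\omega_i,H,H].
\]
Thus these pairs are leading waves, and together they satisfy \eqref{E:SIGN}. Finally, the velocity cancels from $r_i^++r_i^-$, so
\[
\int\langle r_i^++r_i^-,V_0\rangle\,dx=2D^2\widetilde W(0)\Big[a_i\otimes\omega_i,\int\nabla U(0,x)\,dx\Big]=0.
\]
Hence \eqref{E:MEAN} holds for all data.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:ELASTIC}]
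We set
\[
\widetilde W(H):=W(\Id+H)+\frac\mu2\big\{(\tr H)^2-\tr H^2\big\}.
\]
The added term is a quadratic null Lagrangian. It changes neither the equation, nor the total energy, nor the cubic terms. The quadratic part of $\widetilde W$ is $\frac\mu2|H|^2+\frac{\lambda+\mu}{2}(\tr H)^2$, which is positive definite. For $|\xi|=1$, the matrix $\mathbb A(\xi)$ has the simple largest eigenvalue $\lambda+2\mu$, with eigenvector $\xi$. It has the eigenvalue $\mu$ on $\xi^\perp$.

Let $H_s:=\frac12(H+H^\top)$. By \eqref{E:LANDAU}, the cubic part of $\widetilde W$ is
\[
W_3(H)=\frac\lambda2\tr H\,|H|^2+\mu\tr(H_sH^\top H)+\frac{\mathsf A}3\tr H_s^3+\mathsf B\tr H\,|H_s|^2+\frac{\mathsf C}3(\tr H)^3.
\]
For a unit vector $\omega$, the quantity $\frac12D^3\widetilde W(0)[\omega\otimes\omega,H,H]=DW_3(H)[\omega\otimes\omega]$ is therefore
\begin{align*}
&\frac\lambda2|H|^2+(\lambda+2\mathsf B)\tr H\,(\omega\cdot H\omega)+\mu\big(|H\omega|^2+2H_s\omega\cdot H^\top\omega\big)\\
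&\qquad+\mathsf A|H_s\omega|^2+\mathsf B|H_s|^2+\mathsf C(\tr H)^2.
\end{align*}
Let $\xi$ and $b$ be orthonormal. For the pressure wave $H=\xi\otimes\xi$, this expression equals
\[
p\,\gamma_1+(1-p)\gamma_2,\qquad p:=(\xi\cdot\omega)^2\in[0,1].
\]
For the shear wave $H=b\otimes\xi$, it equals
\[
s\,\gamma_3+(1-s)\gamma_4,\qquad s:=(\xi\cdot\omega)^2+(b\cdot\omega)^2\in[0,1].
\]
The sums of these values over $\omega=e_1,e_2,e_3$ are $\gamma_1+2\gamma_2$ and $2\gamma_3+\gamma_4$, respectively. By \eqref{E:ELASTICSIGN}, Corollary~\ref{C:WAVESYSTEMS} applies with $\omega_i=e_i$ and $a_i=(\operatorname{sign}\gamma_1)e_i$. The continuation principle now yields the first assertion.

Finally, $\langle r_i^\pm,V\rangle$ is a linear combination of $\partial_tU_i$, $\partial_iU_i$, and $\dv U$ (no summation). The normal component of a compactly supported divergence-free field has integral zero over every plane. Thus, for divergence-free data, the last assertion of Theorem~\ref{T:MAIN} applies.
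\end{proof}

\subsection{Crystal optics}
In a non-dispersive dielectric filling $\R^3$, Maxwell's equations read
\begin{equation}\label{E:MAXWELL}
\partial_tD=\curl B,\qquad\partial_tB=-\curl\big(\nabla\mathcal E(D)\big),\qquad\dv D=\dv B=0.
\end{equation}
Here $\mathcal E$ is the electric energy density, and $\eta=\mathcal E(D)+\frac12|B|^2$. We assume that $\mathcal E$ is smooth and that
\begin{equation}\label{E:DIELECTRIC}
\mathcal E(D)=\frac12\sum_{j=1}^3\kappa_jD_j^2+\mathcal E_3(D)+O(|D|^4),
\end{equation}
where $\mathcal E_3$ is a cubic form and the $\kappa_j$ are positive. We also assume that either $\kappa_3>\kappa_2$ or $\kappa_1=\kappa_2=\kappa_3$.

\begin{corollary}[\textbf{Every light pulse breaks down}]\label{C:OPTICS}
If the quadratic form $\partial\mathcal E_3/\partial D_3$ is positive or negative definite, then Theorem~\ref{T:MAIN} applies to all non-zero compactly supported data for \eqref{E:MAXWELL}.
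\end{corollary}

\begin{proof}
Here $\Flux_\xi(D,B)=(-\xi\times B,\ \xi\times\nabla\mathcal E(D))$. The eigenvalues of $A(e_1)$ are $0$, $\pm\sqrt{\kappa_2}$, and $\pm\sqrt{\kappa_3}$, so $c:=c(e_1)=\sqrt{\kappa_3}$. The function $c(\cdot)$ is smooth near $\pm e_1$, either because the eigenvalue is simple or because $c(\xi)=\sqrt{\kappa_3}|\xi|$. For the eigenvector $r=\pm(e_3,-ce_2)$, the form \eqref{E:QDEF} is
\[
Q=\pm c\,\frac{\partial\mathcal E_3}{\partial D_3}(D).
\]
We choose the sign that makes $Q$ positive definite in $D$.

If an element of $\Waves$ has $D=0$, then $\xi\times B=0$ and $\xi\cdot B=0$, so $B=0$. Similarly, $D\neq0$ for each non-zero element of $\ker(A(e_1)-c)$. Hence $(e_1,r)$ is a leading wave, and \eqref{E:SIGN} holds with $\ell=1$. Finally, compactly supported divergence-free fields have mean zero, which gives \eqref{E:MEAN}.
\end{proof}

For a crystal with a polar axis $e_3$, the form $\partial\mathcal E_3/\partial D_3$ is typically diagonal. Our condition then says that a static field along the axis shifts the three principal refractive indices in the same direction.

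\subsection{Arbitrary amplitudes}

\begin{theorem}[\textbf{Gradient blowup for all data of any size}]\label{T:LARGE}
Consider either of the following systems on $\R^3$.
\begin{enumerate}
\item[\textbf{I)}] The equations of elasticity \eqref{E:ELASTICITY}, with
\[
W(F)=\sum_{i=1}^3\Big\{\frac\alpha2s_i^2-G(s_i)\Big\},
\]
where the $s_i$ are the singular values of $F$. Here $G$ is smooth and even, $G''$ is bounded, $\sup G''<\alpha$, and $g:=G'$ satisfies
\begin{equation}\label{E:GCONDITION}
0\le g(s)\le g(1)-\frac{(s-1)^2}{C(1+s^2)}\qquad\text{for }s\ge0.
\end{equation}
\item[\textbf{II)}] Maxwell's equations \eqref{E:MAXWELL}, with $\mathcal E$ and the $\kappa_j$ as in and below \eqref{E:DIELECTRIC}. Here $C^{-1}\le\nabla^2\mathcal E\le C$ on $\R^3$, and for one choice of sign,
\[
\pm\Big(\frac{\partial\mathcal E}{\partial D_3}(D)-\kappa_3D_3\Big)\ge\frac{|D|^2}{C(1+|D|^2)}\qquad\text{for all }D\in\R^3.
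\]
\end{enumerate}
Both systems are symmetrizable hyperbolic at every state. Neither has a regular solution on $[0,\infty)$ with non-zero compactly supported data. In particular, every smooth solution with such data has a finite lifespan $T$, and $\limsup_{t\uparrow T}\|\nabla V(t)\|_{L^\infty}=\infty$.
\end{theorem}

An example for \textbf{I)} is the frame-indifferent, isotropic energy
\[
W(F)=\frac\alpha2|F|^2-g_0\log\det(\Id+F^\top F),\qquad0<2g_0<\alpha.
\]
In \textbf{I)}, the reference state is under a hydrostatic stress. One can remove this stress by adding a multiple of $\det F$ to $W$, which does not change the equation. An example for \textbf{II)} is the saturable medium $\mathcal E=\frac12\sum_j\kappa_jD_j^2+\nu D_3|D|^2/(1+|D|^2)$, with $\nu\neq0$ small.

\begin{proof}
In case \textbf{I)}, $W$ is smooth because $G$ is a smooth function of $s^2$. An even convex function, summed over the singular values, is a convex function of the matrix \cite{Le}. Hence $C^{-1}\le D^2W\le C$. We let $\widetilde W(H)$ be $W(\Id+H)$ minus its affine part at $H=0$. In both cases, $\eta$ is then uniformly convex and \eqref{E:COERCIVE} holds on all of state space.

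Suppose that there is a global regular solution with non-zero compactly supported data. By scaling, we may assume that the data are supported in the unit ball. It suffices to show that $V(t)=0$ for some $t$, since this contradicts conservation of energy.

\medskip
\noindent\textbf{Case I).} By isotropy, we may choose coordinates in which $e_1$ is orthogonal to $\int\partial_tU(0,x)\,dx$. If $F=\sum_is_i\,u_i\otimes w_i$ is a singular value decomposition, then
\[
DW(F)=\alpha F-\sum_ig(s_i)\,u_i\otimes w_i.
\]
By \eqref{E:GCONDITION}, $g(1)>0$ and $g'(1)=0$. Thus the linearization of $DW$ at $\Id$ is $H\mapsto\alpha H-\frac12g(1)(H-H^\top)$. The squared wave speeds are $\alpha$ and $\alpha-\frac12g(1)$, so $c(\xi)=\sqrt\alpha\,|\xi|$.

Let $a_i:=u_i\cdot e_1$ and $b_i:=w_i\cdot e_1$. Then \eqref{E:PSYSTEM} holds with
\[
y=\partial_1U_1,\qquad z=\partial_tU_1,\qquad c^2=\alpha,\qquad\Phi=g(1)-\sum_ig(s_i)a_ib_i.
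\]
Since $\sum_ia_i^2=\sum_ib_i^2=1$, we have
\[
2\Phi=\sum_i\Big\{g(s_i)(a_i-b_i)^2+\big(g(1)-g(s_i)\big)(a_i^2+b_i^2)\Big\}.
\]
We now use \eqref{E:GCONDITION} and $a^2+b^2\ge\frac14(a-b)^2+\frac12b^2$. They show that the $i$th summand is at least
\[
\frac1C\Big\{(a_i-b_i)^2+\frac{(s_i-1)^2b_i^2}{1+s_i^2}\Big\}\ge\frac{(s_ib_i-a_i)^2}{C(1+|F|^2)}.
\]
Since $\partial_1U=Fe_1-e_1=\sum_i(s_ib_i-a_i)u_i$, we conclude that
\[
\Phi\ge\frac{|\partial_1U|^2}{C(1+|V|^2)}.
\]
Both $y$ and $z$ have mean zero initially. By Proposition~\ref{P:LARGE}, $\partial_1U=0$ for $t>1/c$. Since $U$ has compact support, $U=0$ for $t>1/c$, and hence $V=0$.

\medskip
\noindent\textbf{Case II).} Now \eqref{E:PSYSTEM} and \eqref{E:PHISIGN} hold with
\[
y=\pm D_3,\qquad z=\pm B_2,\qquad c^2=\kappa_3,\qquad\Phi=\pm\Big(\frac{\partial\mathcal E}{\partial D_3}(D)-\kappa_3D_3\Big).
\]
By Proposition~\ref{P:LARGE}, $D=0$ for $t>1/c$. Then $B$ is curl-free, divergence-free, and compactly supported, so $B=0$ as well.

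\medskip
Finally, the $L^2$ norm of a smooth solution is bounded by its energy. If $\|\nabla V\|_{L^\infty}$ stayed bounded up to the lifespan, then so would $\|V\|_{L^\infty}$, and the continuation principle would extend the solution.
\end{proof}

\end{document}
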